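\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem*{LLL}{Linear Limit Lemma}
\newcommand\PP{{\mathbb P}}
\newcommand\NN{{\mathbb N}}
\newcommand\kk{{\Bbbk}}
\newcommand\OO{{\mathcal O}}
\newcommand\FF{{\mathcal F}}
\newcommand\CC{{\mathcal C}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\init{in}
\DeclareMathOperator\gr{gr}

\begin{document}
\pagestyle{plain}

\title{Reduced linear degenerations of arbitrary projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective variety, in every sufficiently ample embedding, degenerates flatly to a reduced union of linear spaces. The degeneration is an explicit Gr\"obner degeneration. It exists in all characteristics, with no assumption of smoothness, normality or Cohen--Macaulayness.

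This answers the problem of Zeuthen and Zappa in all dimensions, provided that one may re-embed the variety and puts no restriction on the singularities of the limit. We show that neither proviso can be dropped. We also prove that every Cohen--Macaulay variety has a reduced Cohen--Macaulay limit whose components are projective spaces.

As an application, a canonically polarized manifold degenerates to linear spaces in every pluricanonical embedding beyond a bound depending only on its dimension.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Statement of results}

We work over an algebraically closed field $\kk$. A {\bf variety} is a projective scheme of pure dimension $n\geq1$ that is reduced and connected in codimension $1$. It need not be irreducible. A {\bf degeneration} of $X\subseteq\PP^N$ is a flat family in $\PP^N$ over $\kk[[t]]$ whose geometric generic fiber is projectively equivalent to $X$. Its special fiber is the {\bf limit}. A {\bf Gr\"obner degeneration} is one induced by a one-parameter subgroup of $GL_{N+1}$.

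\subsection{Linear limits}

Knutson \cite{K07} gave criteria for a given limit to be reduced. He used them to study Schubert varieties by breaking them into simpler pieces, and ultimately into linear spaces. Here we ask which varieties can be broken up in this way. That is, which varieties have a reduced union of linear spaces as a limit?

For curves, with the further demand that the limit have only nodes, this is Zeuthen's prize problem of 1901. Hartshorne \cite{Ha97} solved it negatively for curves in $\PP^3$. Zappa took up the question for surfaces; see \cite{CCFM1} for the history. Degenerations to unions of planes have been constructed class by class, for instance for K3 surfaces \cite{CLM}, abelian surfaces \cite{GP} and scrolls \cite{CCFM2}.

The general results known to us are of three kinds.
\begin{itemize}
\item Every $X$ degenerates to a scheme defined by monomials. This limit is supported on linear spaces, but it is rarely reduced.
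\item Reduced limits with toric components come from branchvarieties and balanced normal cones \cite{AK,K06}, and from the Seshadri stratifications of Chiriv\`\i, Fang and Littelmann \cite{CFL}. The components need not be linear, or even normal.
\item If $X$ is arithmetically Cohen--Macaulay, it degenerates to the cone over a zero-dimensional linear section. No embedding of $X$ is arithmetically Cohen--Macaulay unless $H^i(X,\OO_X)=0$ for $0<i<n$, so this already misses every irregular surface.
\end{itemize}
Call a limit of the last kind a {\bf book}. It is a reduced union of $n$-planes that all contain one $(n-1)$-plane, the {\bf spine}.

\begin{Theorem}\label{thm:main}
Let $X$ be a variety of dimension $n$. There is an ample line bundle $A$ with the following property. If $L\otimes A^{-1}$ is nef, then $X\subseteq\PP(H^0(X,L)^*)$ has a Gr\"obner degeneration with radical initial ideal, whose limit is a union of $n$-planes. This limit is the union of $n^{n-1}$ books.
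\end{Theorem}

For example, every surface degenerates to a union of two books. If $X\subseteq\PP^N$ is $r$-regular, the $b$-th Veronese embedding has a reduced linear limit for every $b\geq r-1$ (corollary \ref{cor:reg}).

Theorem \ref{thm:main} follows from a criterion that also names the limit. Let $N_1,\ldots,N_b$ be very ample line bundles, and put
$$L=N_1\otimes\cdots\otimes N_b,\qquad V=H^0(X,L).$$
Order $\NN^b$ coordinatewise. For $a\in\NN^b$ write $|a|=\sum a_j$ and $N^a=\bigotimes N_j^{a_j}$. Choose general sections $s_{j,0},\ldots,s_{j,n-1}\in H^0(X,N_j)$ for each $j$, and define
$$
Z_a=\{s_{j,l}=0\text{ for all }j\text{ and all }l<a_j\}\quad(|a|\leq n),
\qquad
e_a=\prod_{j=1}^b s_{j,a_j}\in V\quad(|a|<n).
$$
Then $Z_0=X$ and $\dim Z_a=n-|a|$. Let $\Gamma$ be the finite set $\bigcup_{|a|=n}Z_a$.

We will see that the $e_a$ are linearly independent and vanish on $\Gamma$. Choose a complement $U\subseteq V$ to their span. Let $v_a\in\PP(V^*)$ be the point at which $U$ and all the $e_{a'}$ with $a'\neq a$ vanish. A {\bf flag} is a chain $0=a^0<a^1<\cdots<a^n$ with $|a^i|=i$, together with a point $p\in Z_{a^n}$. Put
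$$
X_0=\bigcup_{\text{flags}}\ \langle v_{a^0},\ldots,v_{a^{n-1}},p\rangle\ \subseteq\ \PP(V^*),
$$
with its reduced structure. Grouping the flags by $a^0,\ldots,a^{n-1}$ exhibits $X_0$ as a union of $b^{n-1}$ books.

\begin{LLL}
Let $X$ be a variety, and assume that
\begin{enumerate}
\item $\Sym^cV\to H^0(X,L^c)$ is onto for all $c\geq1$, and
\item $H^{|a|}(X,L^c\otimes N^{-a})=0$ for all $c\geq1$ and all $a\in\NN^b$ with $0<|a|<n$.
\end{enumerate}
Give $e_a$ the weight $3^{\,n-1-|a|}$, and give $U$ the weight $0$. Then the ideal of lowest-weight forms of the ideal of $X$ is the ideal of $X_0$. In particular it is radical.
\end{LLL}

The following examples, all with $b=1$, show what the hypotheses do. In each, only the italicized hypothesis is violated, and the limit is not $X_0$.
\begin{itemize}
\item {\em Connectedness.} For two skew lines in $\PP^3$, the limit consists of two lines through $v_0$ with an embedded point there.
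\item {\em Hypothesis (1).} A smooth curve of type $(2,4)$ on a quadric is linearly normal but not projectively normal. So it cannot degenerate to a single book, which is arithmetically Cohen--Macaulay.
\item {\em Hypothesis (2).} For the same reason, an abelian surface cannot degenerate to a single book, however ample $L$ is.
\end{itemize}
The last example explains why $L$ is factored. For $b=1$, hypothesis (2) includes the vanishing of $H^i(X,\OO_X)$ for $0<i<n$. If instead $b\geq n$ and the $N_j$ are of comparable size, all the line bundles in (2) are positive.

The $Z_a$ are the intersections of $X$ with the Schubert varieties of a product of projective spaces, in general position. The proof adapts the straightening law of Hodge \cite{Ho,DEP} to these intersections. The idea of applying standard monomial theory to a stratification of an arbitrary variety by general sections is due to \cite{CFL}. What makes the limit linear here is that each stratum has a highly reducible boundary. The strata therefore have small degree, while all the $e_a$ lie in $H^0(X,L)$.

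\subsection{Cohen--Macaulay limits}

A main use of reduced limits in \cite{K07} is to prove that the general fiber is Cohen--Macaulay. The limit $X_0$ above is a cone, so it is Cohen--Macaulay only if $X$ is arithmetically so. A different degeneration always retains the property.

\begin{Theorem}\label{thm:CM}
A variety $X$ of dimension $n\geq2$ is Cohen--Macaulay if and only if, in some embedding, it has a Gr\"obner degeneration to a reduced Cohen--Macaulay scheme whose components are all isomorphic to $\PP^n$.
\end{Theorem}

These components are Veronese varieties. We do not know whether a limit can be made linear and Cohen--Macaulay at once.

\subsection{What cannot be improved}

One cannot always stay in the given embedding.

\begin{Proposition}\label{prop:reg}
If an irreducible variety $X\subseteq\PP^N$ degenerates to a reduced union of linear spaces, then its Castelnuovo--Mumford regularity is at most its degree. Consequently there are irreducible varieties with no such degeneration.
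\end{Proposition}

The examples we obtain are not known to be smooth. We leave open whether every smooth space curve specializes to a reduced union of lines with arbitrary singularities.

Nor can books be avoided, even for smooth varieties.

\begin{Proposition}\label{prop:alb}
Let $X$ be a normal variety with a nonconstant morphism to an abelian variety. Suppose a flat projective family over $\kk[[t]]$ has geometric generic fiber isomorphic to $X$, and special fiber a reduced union of linear spaces. Then some $(n-1)$-plane lies on $r\geq3$ components that span a space of dimension less than $n+r-1$.
\end{Proposition}

So such a limit is never a Stanley--Reisner scheme, and never has normal crossings in codimension $1$. The related question of which smooth varieties have squarefree initial ideals was raised in \cite{CDV}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects standard facts and the properties of the strata $Z_a$. The results stated above are proved in section \ref{sec:proofs}. Section \ref{sec:appl} makes theorem \ref{thm:main} effective for Veronese embeddings, pluricanonical models and abelian varieties.

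\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Initial ideals}

Assign integer weights to a basis of a vector space $V$. For $f\in\Sym V$, let $\init(f)$ be the sum of the terms of {\em lowest} weight. For a homogeneous ideal $I$, let $\init(I)$ be spanned by the $\init(f)$ with $f\in I$. Then $\init(I)$ has the same Hilbert function as $I$, and it defines the limit of a Gr\"obner degeneration \cite[\S15.8]{Ei}.

We will identify initial ideals by a degree argument, as in \cite[lemma 1.7.5]{KM}.

\begin{Lemma}\label{lem:degree}
Let $I$ define a scheme of dimension $n$ and degree $d$. Let $J$ be the ideal of a reduced union of at most $d$ $n$-planes. If $J\subseteq\init(I)$, then $J=\init(I)$.
\end{Lemma}

\begin{proof}
The scheme defined by $\init(I)$ has dimension $n$ and degree $d$, and it is a closed subscheme of the reduced union. If it failed to contain one of the planes, its degree would be less than $d$. So $\init(I)$ vanishes on all of them, and $\init(I)\subseteq J$.
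\end{proof}

\subsection{Sufficiently ample line bundles}

Fujita's vanishing theorem holds in all characteristics \cite{Fu}, \cite[1.4.35--36]{La}. It says that if $\FF$ is coherent and $H$ is ample on a projective scheme, then there is an $m$ with $H^i(\FF\otimes H^m\otimes P)=0$ for all $i>0$ and all nef $P$.

\begin{Lemma}\label{lem:fujita}
There is an ample $A_0$ on $X$ with the following property. If $M\otimes A_0^{-1}$ and $M'\otimes A_0^{-1}$ are nef, then $M$ is very ample and has no higher cohomology, and
$$H^0(M)\otimes H^0(M')\to H^0(M\otimes M')$$
is onto.
\end{Lemma}

\begin{proof}
Fix a very ample $H$, and take $A_0=H^m$ with $m\gg0$. Fujita's theorem for $\OO_X$ gives the vanishing. It also makes $M\otimes H^{-1}$ $0$-regular with respect to $H$, hence globally generated, so $M$ is very ample. Fujita's theorem for the ideal sheaf of the diagonal in $X\times X$ gives the surjectivity.
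\end{proof}

\subsection{The strata}

A general hyperplane section of a reduced projective scheme is reduced, and that of an irreducible one of dimension at least $2$ is irreducible \cite[theorem 6.3]{Jo}. It follows that a general hyperplane section of a variety of dimension at least $2$ is again a variety.

Define $Z_a$ by the same equations for all $a\in\{0,\ldots,n\}^b$. For general $s_{j,l}$ we then have the following.
\begin{itemize}
\item If $|a|\leq n$, then $Z_a$ is reduced of pure dimension $n-|a|$, and its equations form a regular sequence.
\item If $|a|<n$, then $Z_a$ is connected.
\item If $|a|>n$, then $Z_a$ is empty.
\end{itemize}
The intersection $Z_a\cap Z_{a'}$ is the stratum indexed by the coordinatewise maximum of $a$ and $a'$. Hence $\Gamma$ is the disjoint union of the $Z_{a'}$ with $|a'|=n$, and
$$\Gamma_a:=\Gamma\cap Z_a=\bigcup_{a'\geq a,\ |a'|=n}Z_{a'}.$$
Write $\epsilon_j$ for the unit vectors in $\NN^b$, and $R_c=H^0(X,L^c)$.

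\begin{Lemma}\label{lem:strata}
Let $|a|<n$.
\begin{enumerate}
\item The section $e_a$ vanishes on $Z_{a'}$ unless $a'\leq a$.
\item On $Z_a$, the section $e_a$ is a nonzerodivisor, and its zero scheme is the reduced union of the $Z_{a+\epsilon_j}$.
\item Under hypothesis (2) of the Linear Limit Lemma, $R_c\to H^0(Z_a,L^c)$ is onto for every $c\geq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) If $a'_j>a_j$, then the factor $s_{j,a_j}$ of $e_a$ is one of the equations of $Z_{a'}$.

(2) The factor $s_{j,a_j}$ cuts out the reduced Cartier divisor $Z_{a+\epsilon_j}$ on $Z_a$. No two of these divisors share a component, since their intersections have smaller dimension. Suppose $u,v$ are local equations of reduced Cartier divisors with no common component. Then $u$ is a nonzerodivisor modulo $v$, so $(uv)=(u)\cap(v)$ is radical. Induction on the number of factors finishes the proof.

(3) For $c=0$ this holds because $Z_a$ is reduced and connected. Let $c\geq1$. The $i$-th term $K_i$ of the Koszul resolution of $\OO_{Z_a}$ is a sum of line bundles $N^{-a'}$ with $|a'|=i\leq|a|<n$. So $H^i(X,K_i\otimes L^c)=0$ for $i\geq1$. This gives $H^1(X,\mathcal I_{Z_a}\otimes L^c)=0$.
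\end{proof}

By (1), every $e_a$ vanishes on $\Gamma$. The $e_a$ are also linearly independent. Indeed, given a nontrivial relation, choose a term $e_a$ occurring in it with $|a|$ maximal, and restrict to $Z_a$. All the other terms vanish by (1), and this one does not by (2).

\section{Proofs}\label{sec:proofs}

\subsection{A division lemma}

\begin{Lemma}\label{lem:division}
Assume hypothesis (2) of the Linear Limit Lemma. Let $|a|\leq i<n$ and $c\geq1$. Suppose $f\in R_c$ vanishes on every $Z_{a'}$ with $a'\geq a$ and $|a'|=i+1$. Then there are $f_{a'}\in R_{c-1}$ such that
$$f-\sum_{a'\geq a,\ |a'|\leq i}e_{a'}f_{a'}$$
vanishes on $Z_a$.
\end{Lemma}

\begin{proof}
Let $a'\geq a$ with $|a'|=i$. Then $f$ vanishes on each $Z_{a'+\epsilon_j}$. By lemma \ref{lem:strata}(2), the restriction of $f$ to $Z_{a'}$ is $e_{a'}$ times a section of $L^{c-1}$. By lemma \ref{lem:strata}(3), that section lifts to some $f_{a'}\in R_{c-1}$.

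By lemma \ref{lem:strata}(1), $e_{a'}$ vanishes on every $Z_{a''}$ with $|a''|=i$ and $a''\neq a'$. Therefore
$$f-\sum_{a'\geq a,\ |a'|=i}e_{a'}f_{a'}$$
vanishes on all the $Z_{a'}$ with $a'\geq a$ and $|a'|=i$. If $i=|a|$ we are done. Otherwise we repeat the argument with $i-1$ in place of $i$.
\end{proof}

\subsection{Linear limits}

\begin{proof}[Proof of the Linear Limit Lemma]
Let $S=\Sym V$, and write $x_a$ for $e_a$ regarded as a variable, so that $S=(\Sym U)[x_a]$. Let $w_a=3^{\,n-1-|a|}$ be the weight of $x_a$. Let $I$ and $J$ be the ideals of $X$ and $X_0$. By hypothesis (1), $(S/I)_c=R_c$ for all $c$. So the sections produced by lemma \ref{lem:division} are represented by polynomials.

{\bf Generators of $J$.} We claim that $J$ is generated by the following elements, where $g$ denotes a homogeneous element of $\Sym U$:
\begin{enumerate}
\item[(A)] $x_ax_{a'}$, for $a$ and $a'$ incomparable;
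\item[(B)] $g$, for $g$ vanishing on $\Gamma$;
\item[(C)] $x_ag$, for $g$ vanishing on $\Gamma_a$.
\end{enumerate}
Since the $x_a$ vanish on $\Gamma$, the scheme $X_0$ is stable under rescaling each $x_a$ separately. So $J$ is spanned by elements $\mu g$, with $\mu$ a monomial in the $x_a$. Such an element vanishes on the plane of a flag exactly when $\mu$ involves an index outside the flag, or $g(p)=0$. This shows that (A), (B) and (C) lie in $J$.

Conversely, let $\mu g\in J$. If the indices in $\mu$ do not form a chain, then $\mu$ is a multiple of an element (A). If $\mu=1$, then $g$ is an element (B). Otherwise the indices form a chain with a largest element $a$. For each $p\in\Gamma_a$ this chain extends to a flag ending at $p$. So $g$ vanishes on $\Gamma_a$, and $\mu g$ is a multiple of an element (C). This proves the claim.

{\bf The elements (A) lie in $\init(I)$.} Say $|a|\leq|a'|$. Incomparability forces $|a|\geq1$. The factor $e_{a'}$ vanishes on $Z_a$, and the factor $e_a$ vanishes on all the other $Z_{a''}$ with $|a''|=|a|$. So lemma \ref{lem:division}, applied to the stratum $Z_0=X$ with $i=|a|-1$, gives
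$$x_ax_{a'}-\sum_{|a''|<|a|}x_{a''}G_{a''}\ \in\ I$$
for some $G_{a''}\in S$. The first term has weight at most $2w_a$. Every other term has weight at least $3w_a$. So the initial form is $x_ax_{a'}$.

{\bf The elements (B) lie in $\init(I)$.} Lemma \ref{lem:division}, applied to $Z_0$ with $i=n-1$, gives $g-\sum x_{a'}G_{a'}\in I$. The form $g$ has weight $0$, and every other term has positive weight.

{\bf The elements (C) lie in $\init(I)$.} Lemma \ref{lem:division}, applied to $Z_a$ with $i=n-1$, gives a form
$$h=g-\sum_{a'\geq a}x_{a'}F_{a'}$$
that vanishes on $Z_a$. Then $x_ah$ vanishes on every $Z_{a''}$ with $|a''|=|a|$. If $a=0$, this says $x_ah\in I$. If $a\neq0$, we apply lemma \ref{lem:division} again, to $Z_0$ with $i=|a|-1$. In either case
$$x_ag-\sum_{a'\geq a}x_ax_{a'}F_{a'}-\sum_{|a''|<|a|}x_{a''}G_{a''}\ \in\ I.$$
The first term has weight $w_a$, and all the others have larger weight.

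{\bf Counting flags.} We have shown that $J\subseteq\init(I)$. For $|a|=n$, the number of points of $Z_a$ is the intersection number $(N_1^{a_1}\cdots N_b^{a_b})$. The number of chains from $0$ to $a$ in a flag is the multinomial coefficient $\binom na$. So the number of flags is
$$\sum_{|a|=n}\binom na\,(N_1^{a_1}\cdots N_b^{a_b})=(L^n)=\deg X.$$
By lemma \ref{lem:degree}, $J=\init(I)$.
\end{proof}

The proof also gives a standard monomial basis of $\bigoplus R_c$. Let $\mu$ run over the monomials in the $e_a$ whose indices form a chain. Let $a$ be the largest index, with $a=0$ if $\mu=1$. Multiply $\mu$ by forms in $U$ representing a basis of the homogeneous coordinate ring of $\Gamma_a$. These products form a basis, because their initial forms are a basis of $S/J$.

\begin{proof}[Proof of theorem \ref{thm:main}]
We write numerical classes additively. The group of line bundles modulo numerical equivalence is finitely generated. Choose a finite set $\mathcal Q$ of representatives for it modulo $n$. Choose an ample $D$ such that $D\pm nQ$ is nef for every $Q\in\mathcal Q$. Put $A=n(A_0+D)$, with $A_0$ as in lemma \ref{lem:fujita}.

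Suppose $L-A$ is nef. If $\lambda\geq1/n$ and $|\nu|\leq n$, then
\begin{equation}\label{eq:nef}
\lambda L+\nu Q-A_0=\lambda(L-A)+(\lambda n-1)(A_0+D)+(D+\nu Q)
\end{equation}
is nef. Write $L\equiv nM+Q$ with $M$ a line bundle and $Q\in\mathcal Q$. Take $b=n$, and
$$N_1=L\otimes M^{-(n-1)},\qquad N_2=\cdots=N_n=M.$$
Then $N_1\equiv\frac1nL+(1-\frac1n)Q$ and $M\equiv\frac1nL-\frac1nQ$. For $c\geq1$ and $|a|<n$,
$$L^c\otimes N^{-a}\ \equiv\ \Big(c-\frac{|a|}n\Big)L+\Big(\frac{|a|}n-a_1\Big)Q.$$
By (\ref{eq:nef}), lemma \ref{lem:fujita} applies to all these line bundles, including the $L^c$. So the $N_j$ are very ample, and both hypotheses of the Linear Limit Lemma hold.
\end{proof}

\subsection{Cohen--Macaulay limits}

\begin{proof}[Proof of theorem \ref{thm:CM}]
Cohen--Macaulayness is an open condition in proper flat families, which gives one direction.

Let $X$ be Cohen--Macaulay. By Serre vanishing and duality there is a very ample $H$ with
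\begin{equation}\label{eq:van}
H^i(X,H^k)=0\qquad\text{for }0<i<n\text{ and }k\neq0.
\end{equation}
Choose general $s_0,\ldots,s_n\in H^0(X,H)$. Let $B$ be the zero scheme of $s_1,\ldots,s_n$. It consists of $d=(H^n)$ smooth points of $X$, and at each of them the functions $y_i=s_i/s_0$ are local coordinates. We use a deformation to the normal cone of $B$.

Let $\widetilde X$ be the blow-up of $B$, with exceptional divisor $E$. The sections $s_1,\ldots,s_n$ define a morphism $f:\widetilde X\to\PP^{n-1}$ with $f^*\OO(1)=H(-E)$. Its fibers are the curves $C_\lambda\subseteq X$ cut out by $n-1$ independent linear combinations of $s_1,\ldots,s_n$. Since $X$ is Cohen--Macaulay, $f$ is flat and every $C_\lambda$ is Cohen--Macaulay. On $C_\lambda$, one further linear combination $s_\lambda$ is a nonzerodivisor with zero scheme $B$, and $\OO(E)$ restricts to $H$.

{\bf The number $h^0(C_\lambda,H^h)$ does not depend on $\lambda$.} The Koszul complex gives a spectral sequence
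$$E_1^{-j,i}=H^i(X,H^{h-j})\otimes{\textstyle\bigwedge^j}\kk^{n-1}\ \Longrightarrow\ H^{i-j}(C_\lambda,H^h).$$
By (\ref{eq:van}), the only terms of total degree $0$ that can be nonzero are $E_1^{0,0}$ and, when $0<h<n$, the term $E_1^{-h,h}$. No differential leaves the first. The differential $d_r$ maps the second to a subquotient of a sum of copies of $H^{h-r+1}(X,H^r)$, where $1\leq r\leq h$, and this group vanishes by (\ref{eq:van}).

So no differential leaves total degree $0$, and the abutment vanishes in negative degrees. Hence $h^0(C_\lambda,H^h)$ is the alternating sum of the dimensions of the $E_1$ terms of total degree at most $0$. This is independent of $\lambda$. It is $0$ for $h<0$, because then all terms of total degree $0$ vanish.

By Grauert's theorem, $\FF_h=f_*\OO(hE)$ is locally free with fibers $H^0(C_\lambda,H^h)$, and $\FF_{-1}=0$. The inclusion $\FF_{h-1}\to\FF_h$ acts on fibers by multiplication by $s_\lambda$, so it is injective on fibers. Thus $\FF_h/\FF_{h-1}$ is locally free.

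{\bf The limit is reduced.} Filter $T=\bigoplus_{k\geq0}H^0(X,H^k)$ by the order of vanishing along $B$. The sections of $H^k$ of order at least $j$ are
$$H^0\big(\widetilde X,H^k(-jE)\big)=H^0\big(\PP^{n-1},\FF_{k-j}(k)\big).$$
This is zero for $j>k$. Taking leading forms in the coordinates $y_i$, and putting $x_i=x_0y_i$, therefore gives inclusions of graded rings
$$\kk[x_0,\ldots,x_n]\ \subseteq\ \gr T\ \subseteq\ \kk^B\otimes\kk[x_0,\ldots,x_n].$$
Here $x_i$ is the leading form of $s_i$. So $\gr T$ is reduced and finite over the polynomial ring.

By Serre vanishing, any jet along $B$ comes from a section of $H^k$ for $k\gg0$. So the second inclusion becomes an equality after inverting $x_0$. Let $Y=\Proj\gr T$. It has $d$ components, each the image of a map $\PP^n\to Y$. These maps are sections of $Y\to\PP^n$, hence closed embeddings.

{\bf The limit is Cohen--Macaulay.} The open set $x_0\neq0$ of $Y$ is a disjoint union of affine spaces. The open set where $x_1,\ldots,x_n$ do not all vanish is the relative spectrum of $\bigoplus_{h\geq0}\FF_h/\FF_{h-1}$ over $\PP^{n-1}$. It is flat over $\PP^{n-1}$, and its fiber over $\lambda$ is the spectrum of
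$$\bigoplus_{h\geq0}H^0(C_\lambda,H^h)\big/s_\lambda H^0(C_\lambda,H^{h-1})\ \subseteq\ \bigoplus_{h\geq0}H^0(B,H^h).$$
This fiber is a reduced curve, hence Cohen--Macaulay. So $Y$ is Cohen--Macaulay.

{\bf The degeneration is Gr\"obner.} Choose $m$ so that the $m$-th Veronese subring of $\gr T$ is generated in degree $1$. The same then holds for $T$. Take a basis of $H^0(X,H^m)$ adapted to the filtration, weighted by order of vanishing, and let $I$ be the ideal of $X$ in this embedding. Then $\Sym H^0(X,H^m)/\init(I)$ maps onto the $m$-th Veronese subring of $\gr T$. The two rings have the same Hilbert function, so they are isomorphic.
\end{proof}

\subsection{The obstructions}

\begin{proof}[Proof of proposition \ref{prop:reg}]
The limit is equidimensional, so it is a union of $d=\deg X$ linear spaces. Derksen and Sidman \cite{DS} proved that the ideal of a union of $d$ linear spaces is $d$-regular. By semicontinuity of cohomology, the ideal sheaf of $X$ is $d$-regular too. McCullough and Peeva \cite{MP} constructed, over any field, homogeneous prime ideals whose regularity exceeds their degree.
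\end{proof}

\begin{proof}[Proof of proposition \ref{prop:alb}]
Suppose there is no such $(n-1)$-plane. Cut the family with a general linear space of codimension $n-1$. After a finite base change we get a flat family of curves $\CC$ with the following properties. Its generic fiber is smooth and geometrically connected, of some genus $g$, and it has a nonconstant map $\alpha$ to a constant abelian variety. Its special fiber $C_0$ is a reduced union of lines, and the lines through each point are linearly independent.

The arithmetic genus $g$ of such a curve $C_0$ is the first Betti number of its incidence graph. This graph has a vertex for each component and each singular point, and an edge for each branch at a singular point.

The surface $\CC$ is normal, since $C_0$ is reduced. Choose a resolution $\CC'\to\CC$ on which $\alpha$ is a morphism. The special fiber $C_0'$ has a component of multiplicity $1$, so $h^0(\OO_{C'_0})=1$ by \cite[lemma 2.6]{AW}. Hence $h^1(\OO_{C'_0})=g$. Let $W$ be the reduction of $C_0'$, let $\beta$ be the first Betti number of its incidence graph, and let $g_i$ be the geometric genera of its components. Then
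$$\beta+\sum g_i\ \leq\ h^1(\OO_W)\ \leq\ g.$$
On the other hand $W\to C_0$ has connected fibers, so $\beta\geq g$. Therefore every $g_i$ is $0$.

An abelian variety contains no rational curves, so $\alpha$ contracts every component of $W$. The pullback of an ample line bundle then has degree $0$ on the special fiber, and hence on the generic fiber. This contradicts the assumption that $\alpha$ is nonconstant.
\end{proof}

\section{An application to Veronese and pluricanonical embeddings}\label{sec:appl}

The hypotheses of the Linear Limit Lemma are regularity conditions, so they can be checked effectively.

\begin{Corollary}\label{cor:reg}
Let $X\subseteq\PP^N$ be a variety whose ideal sheaf is $r$-regular. For every $b\geq\max(1,r-1)$, the $b$-th Veronese embedding of $X$ has a Gr\"obner degeneration to a reduced union of linear spaces.
\end{Corollary}

\begin{proof}
Take every $N_j=\OO_X(1)$. Hypothesis (1) holds because $H^1(\mathcal I_X(k))=0$ for $k\geq r-1$. For $0<i<n$, the group $H^i(\OO_X(bc-i))$ injects into $H^{i+1}(\mathcal I_X(bc-i))$. The latter vanishes since $bc-i\geq r-(i+1)$. This is hypothesis (2).
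\end{proof}

\begin{Corollary}\label{cor:eff}
Let $M$ be a line bundle on a variety $X$ of dimension $n\geq2$. Suppose $M^m$ is very ample for all $m\geq m_0$, and has no higher cohomology for all $m\geq2$. Then for every $m\geq2nm_0$, the embedding of $X$ by $M^m$ has a Gr\"obner degeneration to a reduced union of linear spaces.
\end{Corollary}

\begin{proof}
Write $m=m_1+\cdots+m_b$ with $m_0\leq m_j\leq2m_0-1$, and take $N_j=M^{m_j}$. We have $m-n(2m_0-1)\geq2$, which gives hypothesis (2).

The same inequality shows that $M^k$ is $0$-regular with respect to each $N_j$ whenever $k\geq m$. By Mumford's theorem \cite[1.8.5]{La}, the map $H^0(M^k)\otimes H^0(N_j)\to H^0(M^{k+m_j})$ is then onto. Applying this for $j=1,\ldots,b$ in turn shows that $H^0(M^k)\otimes H^0(M^m)\to H^0(M^{k+m})$ is onto for $k\geq m$. This gives hypothesis (1).
\end{proof}

Let $X$ be a complex projective manifold of dimension $n\geq2$ with $K_X$ ample, and take $M=K_X$. The vanishing is Kodaira's. One can choose $m_0$ depending only on $n$ \cite{De}, and for surfaces $m_0=5$ \cite{Bo}. For an ample line bundle on an abelian variety, in any characteristic, one can take $m_0=3$.

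A Gr\"obner limit of $X$ lies on every component of the Hilbert scheme that contains $X$. So we obtain the following.

\begin{Corollary}
For each $n\geq2$ there is an integer $m(n)$ with the following property. For $m\geq m(n)$, every component of the Hilbert scheme containing a smooth $m$-canonically embedded complex $n$-fold also contains a reduced union of $n$-planes. One can take $m(2)=20$. The same holds for abelian $n$-folds embedded by the $m$-th power of an ample line bundle, for all $m\geq6n$.
\end{Corollary}

\begin{thebibliography}{CCFM2}

\bibitem[AK]{AK} V. Alexeev and A. Knutson, {\em Complete moduli spaces of branchvarieties}, J. Reine Angew. Math. 639 (2010).

\bibitem[AW]{AW} M. Artin and G. Winters, {\em Degenerate fibres and stable reduction of curves}, Topology 10 (1971).

\bibitem[Bo]{Bo} E. Bombieri, {\em Canonical models of surfaces of general type}, Publ. Math. IH\'ES 42 (1973).

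\bibitem[CCFM1]{CCFM1} A. Calabri, C. Ciliberto, F. Flamini and R. Miranda, {\em On degenerations of surfaces}, arXiv:math/0310009.

\bibitem[CCFM2]{CCFM2} A. Calabri, C. Ciliberto, F. Flamini and R. Miranda, {\em Degenerations of scrolls to unions of planes}, arXiv:math/0601295.

\bibitem[CFL]{CFL} R. Chiriv\`\i, X. Fang and P. Littelmann, {\em Seshadri stratifications and standard monomial theory}, Invent. Math. 234 (2023).

\bibitem[CLM]{CLM} C. Ciliberto, A. Lopez and R. Miranda, {\em Projective degenerations of K3 surfaces, Gaussian maps, and Fano threefolds}, Invent. Math. 114 (1993).

\bibitem[CDV]{CDV} A. Constantinescu, E. De Negri and M. Varbaro, {\em Singularities and radical initial ideals}, Bull. Lond. Math. Soc. 52 (2020).

\bibitem[DEP]{DEP} C. De Concini, D. Eisenbud and C. Procesi, {\em Hodge algebras}, Ast\'erisque 91 (1982).

\bibitem[De]{De} J.-P. Demailly, {\em A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).

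\bibitem[DS]{DS} H. Derksen and J. Sidman, {\em A sharp bound for the Castelnuovo--Mumford regularity of subspace arrangements}, Adv. Math. 172 (2002).

\bibitem[Ei]{Ei} D. Eisenbud, {\em Commutative algebra with a view toward algebraic geometry}, Springer, 1995.

\bibitem[Fu]{Fu} T. Fujita, {\em Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[GP]{GP} M. Gross and S. Popescu, {\em Equations of $(1,d)$-polarized abelian surfaces}, Math. Ann. 310 (1998).

\bibitem[Ha97]{Ha97} R. Hartshorne, {\em Families of curves in $\PP^3$ and Zeuthen's problem}, Mem. Amer. Math. Soc. 130 (1997), no. 617.

\bibitem[Ho]{Ho} W. V. D. Hodge, {\em Some enumerative results in the theory of forms}, Proc. Cambridge Philos. Soc. 39 (1943).

\bibitem[Jo]{Jo} J.-P. Jouanolou, {\em Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[K06]{K06} A. Knutson, {\em Balanced normal cones and Fulton--MacPherson's intersection theory}, Pure Appl. Math. Q. 2 (2006).

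\bibitem[K07]{K07} A. Knutson, {\em Automatically reduced degenerations of automatically normal varieties}, arXiv preprint, 2007.

\bibitem[KM]{KM} A. Knutson and E. Miller, {\em Gr\"obner geometry of Schubert polynomials}, Ann. of Math. 161 (2005).

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MP]{MP} J. McCullough and I. Peeva, {\em Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. 31 (2018).

\end{thebibliography}

\end{document}
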